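\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\into}{\hookrightarrow}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Ham}{Ham}

\title[Volume filling embeddings of arbitrary shapes]{Volume filling symplectic embeddings\\ of arbitrary shapes in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

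\begin{abstract}
We show that in every sufficiently high dimension the symplectic flexibility known for thin ellipsoids and small balls is shared by sets of arbitrary shape. A convex body embeds into any convex body of larger volume as soon as the Gromov width of the target exceeds its own by a dimensional factor. This removes all loss of volume from Guth's theorem on polydisks. Moreover, any connected symplectic manifold of finite volume is fully filled by any sufficiently large number of identical copies of any compact set with positive volume and connected complement. For such sets this proves in high dimensions a conjecture of Schlenk which is false in dimension $4$. The main construction uses an error correcting code to place unexpectedly many disjoint copies of a grid inside a cube.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

For positive numbers $a_1,\dots,a_n$ consider the polydisk
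\[
P(a_1,\dots,a_n)=\{\,z\in\C^n \mid \pi|z_i|^2<a_i \text{ for all } i\,\}
\]
with its standard symplectic form. We measure volume by $\omega^n/n!$ and denote the Gromov width by $w$. The polydisk above has volume $a_1\cdots a_n$ and, by the nonsqueezing theorem \cite{Gr}, width $\min a_i$. If $X$ is compact, then
\[
X\into M
\]
means that some neighborhood of $X$ embeds symplectically in the interior of $M$.

Our question is when the necessary condition $\vol X<\vol M$ is also sufficient.

Most positive answers concern balls and ellipsoids. McDuff and Schlenk \cite{MS} found that all sufficiently thin $4$--dimensional ellipsoids fully fill a ball. Buse and Hind proved the same in dimension $6$ \cite{BH1} and then in all dimensions \cite{BH2}. These results come from blowing up, and they depend on the shape of the domain. For polydisks there is a theorem of Guth \cite{Gu}: width and volume are the only obstructions, provided that one gives up a constant factor in each of them. Our main result says that in high dimensions no volume has to be given up, whatever the shapes of the domain and the target.

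\begin{theorem}\label{main}
There is an integer $n_0$, and for each $n\ge n_0$ a constant $C(n)$, with the following property. Let $X$ be a compact subset of a polydisk $P\subset\C^n$ such that $\C^n\setminus X$ is connected. Let $M$ be a connected symplectic $2n$--manifold containing a symplectically embedded polydisk $P'$. Suppose that
\[
C(n)\,w(P)\le w(P')\qquad\text{and}\qquad C(n)\,w(P)\vol P\le w(P')\vol P'.
\]
Then $X\into M$ if and only if $\vol X<\vol M$.
\end{theorem}

No regularity is required of $X$, and $M$ may be open or have an irrational symplectic class. For convex bodies the polydisks can be dropped from the statement.

\begin{theorem}\label{convex}
For each $n\ge n_0$ there is a constant $C'(n)$ such that any two convex bodies $K,K'\subset\C^n$ with
\[
C'(n)\,w(K)\le w(K')\qquad\text{and}\qquad \vol K<\vol K'
\]
satisfy $K\into K'$.
\end{theorem}

Taking $K'$ to be a ball, we see that every convex body which is thin enough compared with its volume fully fills a ball. Taking both bodies to be polydisks, we obtain Guth's theorem with the optimal constant $1$ in the volume condition.

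Theorem \ref{main} also applies to disconnected sets, and so to packings. Let $X\subset\C^n$ be compact with positive volume and let $M$ have finite volume. Write $rX$ for the image of $X$ under $z\mapsto rz$, and set
\[
p_k(X,M)=\sup\Bigl\{\frac{k\vol (rX)}{\vol M}\Bigm| \textstyle\bigsqcup_k rX\into M\Bigr\}.
\]
The pair has \emph{packing stability} if $p_k(X,M)=1$ for all large $k$.

When $X$ is a ball, McDuff and Polterovich \cite{MP} showed that $p_k\to1$, and Biran \cite{Bi1,Bi2} proved stability for closed rational $4$--manifolds. Stability was extended to closed rational manifolds of any dimension by Buse and Hind \cite{BH1,BH2}, to all closed $4$--manifolds by Buse, Hind and Opshtein \cite{BHO}, and to compact $4$--manifolds with smooth boundary by Edtmair \cite{Ed}. Packings of a ball by balls in dimension at least $6$ were recently determined completely \cite{OA}. Much less is known for other shapes, even for cubes; see the questions in \cite{LMS}. Schlenk \cite{Sc2} conjectured that stability holds for every bounded domain $X$; see also \cite[Section 1.1]{CMM}. In dimension $4$ this fails for two separate reasons. Cristofaro-Gardiner and Hind \cite{CH} found open targets which no domain with smooth boundary can fully pack. Cristofaro-Gardiner, Magill and McDuff \cite{CMM} found smooth domains, diffeomorphic to $T^2\times D^2$, which never fully pack a ball. Neither phenomenon survives in high dimensions.

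\begin{theorem}\label{pack}
Let $n\ge n_0$. Let $X\subset\C^n$ be compact with positive volume and connected complement, and let $M$ be a connected symplectic $2n$--manifold of finite volume. Then there is an $r_0>0$ such that, for all $k$ and all $r_1,\dots,r_k\in(0,r_0]$,
\[
\textstyle\bigsqcup_i r_iX\into M\quad\text{if and only if}\quad \sum_i\vol(r_iX)<\vol M .
\]
In particular $p_k(X,M)=1$ for all sufficiently large $k$.
\end{theorem}

The hypothesis on the complement cannot be omitted; see Remark \ref{shell}. The integer $n_0$ is specified in Definition \ref{defn0}. It is effective but very large, and our proof says nothing about dimension $6$; see Remark \ref{improve}.

Several ingredients of the proof have earlier sources. Edtmair \cite{Ed} related packing stability to factorizations in Hamiltonian groups by studying regions under graphs of Hamiltonians. The link between commutators and Hamiltonian fibrations over surfaces is classical; see Entov \cite{En}. The idea of using a handle and Moser's method to change an area profile by a function of the form $F\circ T-F$ appears in \cite{OA}, for toric profiles under a concavity assumption. Separating two crossing sheets by a motion in another plane is Guth's device \cite[Lemma 3.1]{Gu}, and filling a manifold by cubes joined along thin tubes is due to Schlenk \cite[Chapter 6]{Sc1}. What is new here is the grid packing of Lemma \ref{grid}, the contraction it produces in Lemma \ref{contract}, and the reduction of an arbitrary domain to that setting in Lemma \ref{domain}.

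\subsubsection*{Outline of the paper}
Section \ref{sec2} contains the basic construction. We use it to compare Hamiltonians on a cube modulo a number of commutators which depends only on the dimension.

In Section \ref{sec3} we turn this comparison into an embedding, bring the domain and the target into suitable forms, and prove Theorems \ref{main} and \ref{convex}.

Theorem \ref{pack} is deduced in Section \ref{sec4}.

\section{Packing grids}\label{sec2}

We use the convention $\iota_{X_H}\omega=dH$ and write $\phi_H^\tau$ for the flow of $H$. The letter $c$ denotes universal positive constants. In particular, these do not depend on the dimension.

\subsection{The construction}

Here is the idea. Among $q$ diagonal translates of a square grid in the plane, any two meet but no three do. Taking products of $k$ translates, indexed by the words of a code, gives a very large family of sets in $\C^k$ of which no three come close together. Where two of them meet we separate them by moving one in an additional plane. The function which decides who moves is an average over the $k$ coordinates, so its flow disturbs each coordinate by only $O(1/k)$. This allows $q$ to grow with $k$, and the number of copies then beats every exponential in $k$.

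Let $q\ge2$ and $k\ge1$ be integers. Fix a set of words $\cW=\cW(q,k)\subset\{0,\dots,q-1\}^k$ which is maximal subject to the condition that two different words agree in at most $k/4$ places. A given word agrees in more than $k/4$ places with at most $2^kq^{3k/4}$ words. This gives the Gilbert--Varshamov bound
\begin{equation}\label{code}
|\cW(q,k)|\ge 2^{-k}q^{k/4}.
\end{equation}
Also $|\cW(q,1)|=q$. In the plane $\C=\R^2$ let
\[
\Gamma=(\Z\times\R)\cup(\R\times\Z),\qquad D_\sigma=\sigma\bigl((1,2)^2+4\Z^2\bigr).
\]

\begin{lemma}\label{grid}
There are universal constants $0<\epsilon_0\le1\le L$ for which the following holds. Let $\sigma,\ell_1,\dots,\ell_k>0$ satisfy
\begin{equation}\label{small}
q^2\sigma^2\le\epsilon_0\,k\,\ell_i^2\qquad\text{for all } i .
\end{equation}
Let $O\subset\C^k\times\C$ be the set of $(z,\zeta)$ such that $\zeta\in D_\sigma$ and each $z_i$ lies within $\ell_i/(12q)$ of $\ell_i\Gamma$. Then there are Hamiltonian isotopies of $\C^k\times\C$, indexed by $a\in\cW$ and ending at maps $\psi_a$, such that:
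\begin{enumerate}
\item the sets $\psi_a(O)$ are pairwise disjoint;
\item along the trajectory of a point of $O$, each real coordinate of $z_i$ stays within $\ell_i$ of its initial value, and $\zeta$ stays in $\sigma([1,3]\times[1,2]+4\Z^2)$;
\item $\psi_a$ and $\psi_a^{-1}$ are $L$--Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le j<q$ let $\Gamma_j=\Gamma+(j/q,j/q)$. Choose $\xi_j\colon\C\to[0,1]$ equal to $1$ within $1/(6q)$ of $\Gamma_j$, supported within $1/(3q)$ of $\Gamma_j$, and with first and second derivatives bounded by $cq$ and $cq^2$. At any point at most two of the $\xi_j$ are nonzero, one because of a vertical line and one because of a horizontal line. For $a\in\cW$ put
\[
u_a(z)=\frac1k\sum_{i=1}^k\xi_{a_i}(z_i/\ell_i).
\]
Three different words have pairwise different letters in at least $k/4$ places, so the sum of the three corresponding functions is at most $11/4$. Hence
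\begin{equation}\label{two}
\text{at each point, at most two of the functions $u_a$ are $\ge 15/16$.}
\end{equation}
Order $\cW$, fix a smooth $\vartheta\colon[0,1]\to[0,1]$ with $\vartheta=0$ on $[0,15/16]$ and $\vartheta(1)=1$, and set
\[
\eta_a=\sum_{b<a}\vartheta(u_b).
\]
By \eqref{two}, locally at most two terms of this sum are nonzero, and at most one is nonzero at a point where $u_a=1$. The Hessian of $u_b$ is block diagonal. So, with $\ell=\min\ell_i$ and using the operator norm,
\[
0\le\eta_a\le2,\qquad |\nabla_{z_i}\eta_a|\le\frac{cq}{k\ell_i},\qquad |\nabla\eta_a|\le\frac{cq}{\sqrt k\,\ell},\qquad \|\nabla^2\eta_a\|\le\frac{cq^2}{k\ell^2}.
\]

Fix a $4\Z^2$--periodic function $\kappa_1$ on $\C$ whose Hamiltonian vector field is $(1,0)$ near $[1,3]\times[1,2]$, and let $\kappa(\zeta)=\sigma^2\kappa_1(\zeta/\sigma)$. The isotopy indexed by $a$ first translates each $z_i$ by $\ell_i(a_i/q,a_i/q)$. It then follows the flow of $\kappa(\zeta)\eta_a(z)$ for time $1$.

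By \eqref{small} the Hessian of $\kappa\eta_a$ is bounded by a universal constant, which gives (3). During the flow, $z_i$ moves by at most
\[
\frac{c\,\sigma^2q}{k\ell_i}\le\frac{c\,\epsilon_0\ell_i}{q}\le\frac{\ell_i}{12q},
\]
provided that $\epsilon_0$ is small. Therefore $u_a=1$ along the flow line of any translated point of $O$. The function $\eta_a$ is constant along this flow line, with value in $[0,1]$, and $\zeta$ is moved to the right by $\sigma\eta_a$. This gives (2).

Finally suppose that $(z,\zeta)$ lies in both $\psi_a(O)$ and $\psi_b(O)$, where $b<a$. Then $u_a(z)=u_b(z)=1$, so $\eta_a(z)=1$ and $\eta_b(z)=0$ by \eqref{two}. Thus $\zeta$ belongs to both $D_\sigma+(\sigma,0)$ and $D_\sigma$. These sets are disjoint, and (1) follows.
\end{proof}

\subsection{Dyadic functions}\label{sec22}

From now on $m=n-1$ and $U=(0,1)^{2m}\subset\C^m$. We write $\Ham(U)$ for the group of compactly supported Hamiltonian diffeomorphisms of $U$. A \emph{square of generation $s$} is a closed dyadic subsquare of $[0,1]^2$ of side $2^{-s}$. A \emph{cube of generation $s$} is a product of $m$ such squares. The \emph{children} of a square or cube are those of the next generation contained in it.

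Fix a large integer $S$ and a number $0<\delta\le 2^{-S}/(100Sm^4)$. None of our estimates will depend on $S$ or $\delta$. For a square $v$ let $v[r]$ be the set of its points at distance at least $r$ from $\partial v$. For each square $v$ of generation $s\le S$ choose a smooth $\chi_v\colon\C\to[0,1]$ which is supported in $\Int v[(3s+1)\delta]$ and equals $1$ on $v[(3s+2)\delta]$. We require the functions of one generation to be translates of each other, and each $\chi_v$ to be invariant under the quarter turn of $v$. Note that $\chi_v=1$ near $\supp\chi_{v'}$ whenever $v'\subsetneq v$.

Let $\cA\subset C_c^\infty(U)$ be the linear span of the products $\chi_{v_1}\otimes\dots\otimes\chi_{v_m}$, where the squares may have different generations. For $v\neq v'$ the differentials of $\chi_v$ and $\chi_{v'}$ have disjoint supports. Hence any two functions in $\cA$ Poisson commute.

\begin{lemma}\label{odometer}
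There are $T_1,\dots,T_m\in\Ham(U)$ preserving $\cA$ such that any two products $\chi_{v_1}\otimes\dots\otimes\chi_{v_m}$ with the same list of generations differ by an element of
\[
\cN=\Bigl\{\,\sum_{i=1}^m(F_i\circ T_i-F_i)\Bigm| F_i\in\cA\Bigr\}.
\]
\end{lemma}

\begin{proof}
For a square $v$ of generation $s<S$, let $R_v$ be a Hamiltonian diffeomorphism of the plane which is supported in $\Int v[(3s+2)\delta]$ and is the quarter turn on $v[(3s+3)\delta]$. It permutes the functions $\chi_{v'}$ with $v'\subsetneq v$ and fixes all the others. Choose squares $v_0\supset v_1\supset\dots\supset v_{S-1}$ of generations $0,1,\dots,S-1$, and let $T=R_{v_0}R_{v_1}\cdots R_{v_{S-1}}$.

This is the usual adding machine. It permutes the four squares of generation $1$ cyclically, and $T^4$ acts on the subsquares of $v_1$ as $R_{v_1}\cdots R_{v_{S-1}}$ does. By induction, $T$ permutes the functions of each generation in a single cycle. Let $T_i$ act as $T$ on the $i$--th coordinate, cut off outside a neighborhood of the supports of the functions in $\cA$. One product can be carried to the other by repeatedly applying the $T_i$, and the lemma follows by telescoping.
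\end{proof}

We write $f\equiv f'$ if $f-f'\in\cN$. For a cube $Q=v_1\times\dots\times v_m$ let $\chi_Q=\chi_{v_1}\otimes\dots\otimes\chi_{v_m}$. Let $b_s$ be the sum of the $\chi_v$ of generation $s$, and define
\[
p_s=b_s-b_{s+1},\qquad B_s=b_s\otimes\dots\otimes b_s,\qquad W_s=B_s-B_{s+1}\quad(s<S),\qquad W_S=B_S .
\]
All of these functions are nonnegative, and $B_s=\sum_{t=s}^SW_t$. The function $p_s$ is supported within $(3S+2)\delta$ of the grid $2^{-s-1}\Gamma$. For $s<S$ one should think of $W_s$ as the walls which appear when the cubes of generation $s$ are subdivided. By Lemma \ref{odometer},
\begin{equation}\label{average}
\chi_Q\equiv\vol(Q)\,B_s\qquad\text{for every cube $Q$ of generation $s$.}
\end{equation}

\subsection{Packing the walls}

We split the walls into pieces to which Lemma \ref{grid} applies. Let
\[
q_A=\bigl\lfloor\tfrac12\sqrt{\epsilon_0(m-1)}\bigr\rfloor,\qquad q_B=m^4,
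\]
and assume $m$ is so large that $q_A\ge2$. Let $\Delta$ be the least integer with $4q_B^2\le\epsilon_04^\Delta$. Then $\Delta=O(\log m)$.

\begin{definition}
A \emph{pattern} $\nu$ consists of a set $J\subset\{1,\dots,m\}$, an index $l\notin J$, integers $d_i$ for $i\in J\cup\{l\}$, and an integer $q$. We use the following patterns.
\begin{itemize}
\item[(A)] There is one for each $(d_1,\dots,d_m)\in\{0,\dots,\Delta-1\}^m$. Here $l$ is an index with $d_l$ maximal, $J$ consists of all other indices, and $q=q_A$.
\item[(B)] There is one for each ordered pair $i\ne l$. Here $J=\{i\}$, $d_i=0$, $d_l=\Delta$, and $q=q_B$.
\end{itemize}
We put $k_\nu=|J|$ and $N_\nu=|\cW(q,k_\nu)|$. For $s\le S-\Delta$, let $W_{\nu,s}\in\cA$ be the tensor product with factor $p_{s+d_i}$ at each $i\in J$, factor $b_{s+d_l}$ at $l$, and factor $b_s$ at any remaining index.
\end{definition}

Expand every factor of $B_s$ as $b_s=p_s+\dots+p_{s+\Delta-1}+b_{s+\Delta}$. Then $W_s$ is the sum of the terms containing at least one factor $p_s$. A term with no factor $b_{s+\Delta}$ is bounded by $W_{\nu,s}$ for its own pattern of type (A). Any other term of $W_s$ occurs in the expansion of some $W_{\nu,s}$ of type (B). Therefore
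\begin{equation}\label{split}
W_s\le\sum_\nu W_{\nu,s}.
\end{equation}

For $s\ge3$ let $v(s)=[2^{2-s},2^{3-s}]\times[0,2^{2-s}]$ and $Z_s=v(s)^m$. The cube $Z_s$ has generation $s-2$, and these cubes have disjoint interiors. We use $Z_s$ as a workspace for the walls of generation $s$.

\begin{lemma}\label{relation}
There is a number $\Theta=c\,m^{3/2}2^\Delta\ge1$ with the following property. For every pattern $\nu$ and every $3\le s\le S-\Delta$, there are nonnegative functions $Y_{\nu,s},G_{\nu,s}\in\cA$ and Hamiltonian diffeomorphisms $\psi_{\nu,s,a}$ for $1\le a\le N_\nu$, all supported in $\Int Z_s$, such that:
\begin{enumerate}
\item $Y_{\nu,s}\le1$, the sets $\psi_{\nu,s,a}(\supp Y_{\nu,s})$ are pairwise disjoint, and $G_{\nu,s}=1$ near their union;
\item $Y_{\nu,s}\equiv4^{-k_\nu-2}\vol(Z_s)\,W_{\nu,s}$;
\item $G_{\nu,s}\equiv\sum_{t=s-2}^S\mu_tW_t$, where $0\le\mu_t\le\vol(Z_s)\min(1,N_\nu\Theta\,2^{s-t})$.
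\end{enumerate}
\end{lemma}

\begin{proof}
We define $Y=Y_{\nu,s}$ as a tensor product, keeping a part of each factor of $W_{\nu,s}$.
\begin{itemize}
\item At $i\in J$, sum the functions $\chi_v-\sum_{v'\text{ child of }v}\chi_{v'}$ over the squares $v$ of generation $s+d_i$ which lie in the square concentric with $v(s)$ and of half its side.
\item At $l$, sum the $\chi_v$ over the squares $v\subset v(s)$ whose interior is a component of $D_\sigma$, where $\sigma=2^{-s-d_l}$.
\item At any other index, sum the $\chi_v$ over the squares $v\subset v(s)$ of generation $s$.
\end{itemize}
The squares used fill the fractions $1/4$, $1/16$ and $1$ of $v(s)$, respectively. So (2) follows from Lemma \ref{odometer}.

Apply Lemma \ref{grid} to the coordinates in $J$ and the coordinate $l$, with $\ell_i=2^{-s-d_i-1}$, leaving all other coordinates fixed. Condition \eqref{small} holds in type (A) because $\sigma\le2\ell_i$, and in type (B) by the choice of $\Delta$. By our bound on $\delta$, the support of $Y$ projects into the set $O$. We obtain $N_\nu$ maps $\psi_a$ of $\C^m$ which take $\supp Y$ to disjoint sets. By Lemma \ref{grid}(2), the trajectories of $\supp Y$ stay in the interior of $\{\chi_{Z_s}=1\}$. So we can cut off the Hamiltonians inside $Z_s$ without changing these trajectories. This defines the $\psi_{\nu,s,a}$.

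Let $E=\bigcup_a\psi_a(\supp Y)$. For a cube $Q$ of generation $t$ put $W_Q=\chi_Q-\sum_{Q'\text{ child of }Q}\chi_{Q'}$ if $t<S$, and $W_Q=\chi_Q$ if $t=S$. The sum of the $W_Q$ over all cubes $Q\subset Z_s$ is $\chi_{Z_s}$. Let $G_{\nu,s}$ be the sum over only those $Q\subset Z_s$ which meet $E$. The omitted terms vanish near $E$, so (1) holds. By \eqref{average} we have $W_Q\equiv\vol(Q)W_t$. Thus $G_{\nu,s}\equiv\sum\mu_tW_t$, where $\mu_t\le\vol Z_s$ is the total volume of the cubes of generation $t$ in $Z_s$ which meet $E$.

For the other bound on $\mu_t$ we may assume that $\Theta2^{s-t}\le1$. Put $r=L\sqrt{2m}\,2^{-t}$ and fix $i\in J$. Since $\ell_i\ge2^{-s-\Delta}$, we have $r\le\ell_i/m$ if the constant in $\Theta$ is large enough. By Lemma \ref{grid}(3), the cubes in question are covered by the images under the $\psi_a$ of the $r$--neighborhood of $\supp Y$. This neighborhood lies in the cube obtained by enlarging $Z_s$ by $r$ on every side, which has volume at most $(1+1/m)^{2m}\vol Z_s\le e^2\vol Z_s$. It also lies in the set where $z_i$ is within $2r$ of $\ell_i\Gamma$, which takes up a fraction at most $cr/\ell_i$ of the enlarged cube. As the $\psi_a$ preserve volume,
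\[
\mu_t\le cN_\nu\frac{r}{\ell_i}\vol Z_s\le N_\nu\Theta\,2^{s-t}\vol Z_s. \qedhere
\]
\end{proof}

\begin{definition}
For $h,H\in\cA$ we write $h\preceq H$ if
\[
H-h\equiv f_0+\sum_{\nu}\sum_{s=3}^{S-\Delta}c_{\nu,s}\,(G_{\nu,s}-N_\nu Y_{\nu,s})
\]
for some nonnegative $f_0\in\cA$ and some numbers $c_{\nu,s}\ge0$. We also set
\[
g=m+\sum_\nu N_\nu .
\]
\end{definition}

The relation $\preceq$ is transitive, and it is preserved by sums and by positive multiples. The essential point is that $g$ depends only on $m$.

Smooth paths $[0,1]\to\Ham(U)$ form a group under pointwise composition, and we regard the flow $\phi_H$ as an element of it. Call $[a,b]=aba^{-1}b^{-1}$ a \emph{based commutator} if the path $b$ starts at the identity. Any conjugate of a based commutator is again one.

\begin{lemma}\label{commutators}
If $h\preceq H$, then there are nonnegative $f_0,\dots,f_r\in C_c^\infty(U)$ and based commutators $[a_i,b_i]$ with
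\begin{equation}\label{factor}
\phi_H=\phi_h\,\phi_{f_0}\cdots\phi_{f_r}\,[a_1,b_1]\cdots[a_g,b_g].
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_\nu=\sum_sc_{\nu,s}Y_{\nu,s}$ and $G_\nu=\sum_sc_{\nu,s}G_{\nu,s}$. Since functions in $\cA$ commute, $\phi_H$ is the product of the flows of $h$, of $f_0$, of the functions $G_\nu-N_\nu Y_\nu$, and of $m$ functions $F_i\circ T_i-F_i$. The flow of $F_i\circ T_i-F_i$ is the based commutator $[T_i^{-1},\phi_{F_i}]$.

The workspaces are disjoint, so a single map $\psi_{\nu,a}=\prod_s\psi_{\nu,s,a}$ treats all generations at once. By Lemma \ref{relation}(1), the function
\[
f_\nu=G_\nu-\sum_aY_\nu\circ\psi_{\nu,a}^{-1}
\]
is nonnegative, and all terms on the right commute with each other. Hence
\[
\phi_{G_\nu-N_\nu Y_\nu}=\phi_{f_\nu}\Bigl(\prod_{a=1}^{N_\nu}[\psi_{\nu,a},\phi_{Y_\nu}]\,\phi_{Y_\nu}\Bigr)(\phi_{Y_\nu})^{-N_\nu},
\]
which is $\phi_{f_\nu}$ times $N_\nu$ based commutators. Moving all commutators to the right by conjugation gives \eqref{factor}.
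\end{proof}

\subsection{The contraction}

For integers $u\ge-2$ put
\[
\theta_u=\sum_\nu\frac{4^{k_\nu+2}}{N_\nu}\min(1,N_\nu\Theta\,2^{-u}).
\]
These numbers depend only on $m$.

\begin{lemma}\label{contract}
For $3\le s\le S-\Delta$ we have $W_s\preceq\sum_{t=s-2}^S\theta_{t-s}W_t$. Moreover $\sum_u\theta_u\to0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{split}, parts (2) and (3) of Lemma \ref{relation}, and the relation $Y_{\nu,s}\preceq G_{\nu,s}/N_\nu$. For the second, we have
\[
\sum_u\theta_u\le\sum_\nu\frac{4^{k_\nu+2}}{N_\nu}\bigl(\log_2(N_\nu\Theta)+5\bigr),
\]
and $\log\Theta=O(\log m)$. There are fewer than $m^2$ patterns of type (B), each with $k_\nu=1$ and $N_\nu=m^4$. Together they contribute $O(m^{-2}\log m)$. There are $\Delta^m$ patterns of type (A). They all have the same $N_\nu=N$, and $N\ge(c\,m^{1/8})^{m-1}$ by \eqref{code}. Together they contribute
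\[
O\bigl((4\Delta)^mN^{-1/2}\log m\bigr),
\]
which tends to zero because $\Delta=O(\log m)$.
\end{proof}

\begin{definition}\label{defn0}
Let $n_0\ge3$ be an integer such that $q_A\ge2$ and $\sum_u\theta_u\le1/32$ whenever $m\ge n_0-1$.
\end{definition}

We assume from now on that $n\ge n_0$. The $\theta_u$ decay exponentially in $u$, so we can fix $\beta>0$ with
\begin{equation}\label{moment}
\sum_u\theta_u2^{\beta|u|}\le\frac1{16}.
\end{equation}
The next statement says that walls of any height $A$ can be absorbed, as long as they are fine enough.

\begin{proposition}\label{compare}
Let $3\le s_0<S_0$ be integers and let $A,V,V',\Lambda$ be positive numbers with
\[
V\le A,\qquad V<\Lambda+V',\qquad 16\cdot4^{-s_0}A\le\Lambda .
\]
Then for all sufficiently large $S$, and any $\delta$ as above,
\[
A(B_{s_0}-B_{S_0})+VB_{S_0}\ \preceq\ \Lambda B_0+V'B_{S_0}.
\]
\end{proposition}

\begin{proof}
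Take $S\ge S_0+\Delta$. We introduce the slowly decreasing weights $\gamma_t=\min(1,2^{-\beta(t-S_0)})$, and put
\[
E_j=\sum_{t=j}^{S-\Delta}\gamma_tW_t,\qquad E'=\sum_{t=S-\Delta+1}^S\gamma_tW_t .
\]
Since $\gamma_s\le2^{\beta|t-s|}\gamma_t$, Lemma \ref{contract} and \eqref{moment} give $E_j\preceq\frac1{16}(E_{j-2}+E')$ for $3\le j\le s_0$. We apply this $\lfloor(s_0-1)/2\rfloor$ times and obtain
\[
E_{s_0}\preceq16\cdot4^{-s_0}E_0+E'.
\]
Using $V\le A$ in the first step, we find
\begin{align*}
A(B_{s_0}-B_{S_0})+VB_{S_0}&\le A(E_{s_0}+E')+V\sum_{t=0}^S(1-\gamma_t)W_t\\
&\preceq\sum_{t=0}^S\bigl(\Lambda\gamma_t+V(1-\gamma_t)\bigr)W_t+2AE'.
\end{align*}
In the last expression the coefficient of $W_t$ is $\Lambda$ for $t<S_0$. For $t\ge S_0$ it is at most $\max(\Lambda,V)+2A\gamma_{S-\Delta}$, which is less than $\Lambda+V'$ when $S$ is large. So this expression is pointwise at most $\Lambda B_0+V'B_{S_0}$.
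\end{proof}

\section{Volume filling embeddings}\label{sec3}

In Section \ref{sec31} we recall Guth's theorem and show that a factorization \eqref{factor} yields an embedding. In Section \ref{sec32} we reduce the domain and the target to regions under graphs, with an arbitrarily small loss of volume. The pieces are assembled in Section \ref{sec33}. Points of $\C^n=\C^m\times\R^2$ are written $(z,x,y)$, and the form on the last factor is $dx\wedge dy$.

\subsection{Surfaces with handles}\label{sec31}

\begin{theorem}[Guth {\cite[Theorem 1]{Gu}}]\label{guth}
There is a constant $C_0=C_0(n)\ge1$ such that a polydisk $P\subset\C^n$ embeds symplectically in a polydisk $P'\subset\C^n$ whenever $C_0\,w(P)\le w(P')$ and $C_0\vol P\le\vol P'$.
\end{theorem}

A \emph{surface of genus $g$} will be compact and connected, with one boundary circle and an area form. The next lemma is \cite[Lemma 3.1]{Gu} with $g$ handles in place of one.

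\begin{lemma}\label{handles}
There is a constant $C_g>0$ such that $[0,1]^2\times\Sigma'\into P(4,a+C_g)$ for every surface $\Sigma'$ of genus $g$ and area at most $a$.
\end{lemma}

\begin{proof}
Draw in the plane a disk with $g$ pairs of bands attached, so that the two bands of each pair cross once and there are no other overlaps. This is an immersed surface of genus $g$, and its product with $[0,1]^2$ is immersed in $\C^2$. Near each crossing let one band be straight, with coordinate $u$ along it. Let $\vartheta(u)$ be a bump function, with values in $[0,1]$, which equals $1$ near the crossing.

Over that band, apply the time $1$ map of $2\vartheta(u)\operatorname{Im}z_1$, where $z_1\in[0,1]^2$. This moves the square to the right by $2\vartheta(u)$, and so removes the double points. Where $\vartheta'\ne0$ it also moves the band sideways by at most $2|\vartheta'|$. This creates no new double points if the picture is drawn at a large enough scale.

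Finally, enlarge the disk by area $a$, away from the bands. By Moser's theorem $\Sigma'$ embeds in the resulting surface. The planar picture lies in a disk of area $a+C_g$, and $z_1$ stays in $[0,3]\times[0,1]$.
\end{proof}

Let $\Sigma$ be a surface of genus $g$. Choose a collar $[-\epsilon_1,0]\times\R/\Z$ of its boundary $\{x=0\}$ on which the area form is $dx\wedge dy$, and attach the cylinder $[0,\infty)\times\R/\Z$. Fix a smooth function $\rho(y)\ge0$ of integral $1$, supported in $(1/2,1)$. For a number $a\ge0$ and for nonnegative $h,H\in C_c^\infty(U)$ define
\begin{align*}
\Sigma(a)&=\Sigma\cup\{0\le x\le a\rho(y)\},\\
\Sigma[H]&=\{(z,\zeta)\mid z\in U,\ \zeta\in\Sigma(H(z))\},\\
R(h)&=\{(z,x,y)\mid z\in U,\ 0<x<h(z),\ 0<y<1\}.
\end{align*}
The last two sets carry the product symplectic forms.

\begin{lemma}\label{moser}
If nonnegative functions $h$ and $H$ admit a factorization \eqref{factor}, then $R(h)$ embeds symplectically in $\Sigma[H]$. This holds however small the area of $\Sigma$ is.
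\end{lemma}

\begin{proof}
We first arrange for all the paths to start at the identity. Choose a smooth $\lambda\colon[-1,1]\to[0,1]$ with $\lambda=0$ on $[-1,0]$ and $\lambda(1)=1$, and reparametrize the $a_i$ and $b_i$ by $\lambda$. On $[-1,0]$ we now have $b_i=\mathrm{id}$, so there we may replace $a_i$ by a path starting at the identity and constant near $0$. For all $\tau\in[-1,1]$, with $\lambda=\lambda(\tau)$, we get
\begin{equation}\label{holonomy}
\phi_H^1=\phi_H^{1-\lambda}\,\phi_h^\lambda\,\phi_{f_0}^\lambda\cdots\phi_{f_r}^\lambda\,\prod_{i=1}^g[a_i(\tau),b_i(\tau)].
\end{equation}

Next we build a smooth family of $1$--forms $\alpha_\tau$ on $U\times\Sigma$ with compact support. Let $\Sigma_0$ be $\Sigma$ with the collar $\{x>-\epsilon_1\}$ removed. Present $\Sigma_0$ as a disk with $2g$ bands, labelled by the $a_i$ and $b_i$, so that going once around the boundary reads off the product of commutators. We may assume that the free sides of the bands lie in the arc $0<y<1/4$ of $\partial\Sigma_0$.

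On the disk set $\alpha_\tau=0$. On a band let $u$ be a coordinate along the band, depending only on $y$ near the free sides, and set $\alpha_\tau=F_\tau(z,u)\,du$. Here $F_\tau$ vanishes near the ends of the band and, as a Hamiltonian with time $u$, generates the corresponding map $a_i(\tau)$ or $b_i(\tau)$. We obtain $F_\tau$ from the part of the path between $-1$ and $\tau$, so that it is smooth in $\tau$ and $F_{-1}=0$. Near $\partial\Sigma_0$ we then have $\alpha_\tau=A_\tau(z,y)\,dy$, where $A_\tau$ is supported in $0<y<1/4$ and generates the product of commutators.

Let $\rho_r,\dots,\rho_0,\rho_h$ be bump functions of integral $1$ with disjoint supports, placed in this order in $(1/4,1/2)$. We take $\{\rho_h>0\}$ to be an interval. Put
\[
G_\tau(z,y)=(1-\lambda)\rho(y)H(z)+\lambda\rho_h(y)h(z)+\lambda\sum_j\rho_j(y)f_j(z)\ \ge0 .
\]
On the collar set $\alpha_\tau=(A_\tau+\vartheta(x)G_\tau)\,dy$, where $\vartheta$ is nondecreasing, equals $0$ near $-\epsilon_1$ and equals $1$ near $0$.

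Let $\Omega$ be the product form on $U\times\Sigma$ and $\Omega_\tau=\Omega+d\alpha_\tau$. Then $\Omega_\tau^n=\Omega^n$ over $\Sigma_0$, and $\Omega_\tau^n=(1+\vartheta'G_\tau)\Omega^n$ over the collar. So every $\Omega_\tau$ is symplectic.

We claim that these forms are all diffeomorphic. On $U\times\partial\Sigma$ the characteristic direction of $\Omega_\tau$ is spanned by $\xi_\tau=\partial_y+X_{L_\tau}$, where $L_\tau=A_\tau+G_\tau$. Let $\varphi_\tau^y$ be the isotopy generated by $L_\tau$, and define $e_\tau$ by
\[
e_\tau(\varphi_\tau^y(z),y)=\int_0^y\partial_\tau L_\tau(\varphi_\tau^{y'}(z),y')\,dy'.
\]
The Hamiltonian vector field of $e_\tau(\cdot,1)$ is $(\partial_\tau\varphi^1_\tau)\circ(\varphi_\tau^1)^{-1}$, and this vanishes by \eqref{holonomy}. Having compact support, $e_\tau(\cdot,1)$ is zero. Hence $e_\tau$ is a smooth function on $U\times\R/\Z$ with $de_\tau(\xi_\tau)=\partial_\tau\alpha_\tau(\xi_\tau)$. Extend it to $U\times\Sigma$ by a cutoff in the collar, and define a vector field $Z_\tau$ by
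\[
\iota_{Z_\tau}\Omega_\tau=de_\tau-\partial_\tau\alpha_\tau .
\]
It has compact support, and it is tangent to the boundary because $\Omega_\tau(Z_\tau,\xi_\tau)=0$. Its flow pulls $\Omega_\tau$ back to $\Omega_{-1}$, which proves the claim.

At $\tau=-1$ we have $\alpha_{-1}=\vartheta\rho H\,dy$. So $(z,x,y)\mapsto(z,x+\vartheta(x)\rho(y)H(z),y)$ identifies $(U\times\Sigma,\Omega_{-1})$ with $\Sigma[H]$. At $\tau=1$, the same formula with $\rho_hh$ in place of $\rho H$ identifies the part of the collar over $\{\rho_h>0\}$ with a region containing $\{0<x<\rho_h(y)h(z)\}$. The area preserving map $(x,y)\mapsto(x/\rho_h(y),\int_0^y\rho_h)$ takes the latter set onto $R(h)$.
\end{proof}

\subsection{Preparing the domain and the target}\label{sec32}

The cubes and squares in this subsection need not be dyadic. The first lemma gathers most of a wide flat ribbon into a thin cable.

\begin{lemma}\label{cable}
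Let $Q\subset\C^m$ be a closed cube with center $z_Q$, and let $\epsilon,r>0$. There are a finite union of closed cubes $Q'\subset\Int Q$ with $\vol Q'>(1-\epsilon)\vol Q$, and a Hamiltonian diffeomorphism $\Phi$ with compact support in $\Int Q\times(-r,r)\times(0,3)$, such that for $z\in Q'$
\[
\Phi(z,0,y)=(z',x',y),\qquad\text{where } |z'-z_Q|<r \text{ if } 1\le y\le2 .
\]
\end{lemma}

\begin{proof}
Divide $Q$ into equal subcubes $Q_a$ of diameter less than $r$, with centers $z_a$. Choose compactly supported functions $\vartheta_1,\vartheta_2$ on $(0,3)$ such that $0\le\vartheta_2\le1$, $\vartheta_2=1$ on $[1,2]$, $\vartheta_1=1$ near $\supp\vartheta_2$, and $\int\vartheta_1=0$. Choose distinct numbers $x_a$ with $|x_a\vartheta_1|<r/2$. Fill most of each $\Int Q_a$ by disjoint closed cubes $\mathsf c$ of very small diameter, and let $Q'$ be their union. We move the strands $\mathsf c\times\{0\}\times[0,3]$ in two steps.

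First, for $\mathsf c\subset Q_a$, shift the strand to $x=x_a\vartheta_1(y)$. This is generated by a compactly supported function of $y$. The coordinate $z$ is unchanged, so the strands stay disjoint.

Second, apply the flow of $\vartheta_2(y)\ell_{\mathsf c}(z)$. Here $\ell_{\mathsf c}$ is the affine function which vanishes at the center of $\mathsf c$ and generates the translation by $z_Q-z_a$. Both $y$ and $\ell_{\mathsf c}$ are conserved. At time $\tau$ the point $z$ has been translated by $\tau\vartheta_2(y)(z_Q-z_a)$, and so it remains in $\Int Q$. The coordinate $x$ has changed by at most $|\vartheta_2'|\max_{\mathsf c}|\ell_{\mathsf c}|$, which is as small as we like. Strands with the same index $a$ undergo the same translation in $z$, so they stay disjoint. Strands with different indices are separated by $x$ over $\supp\vartheta_2$, and by $z$ elsewhere.

Thus the strands are disjoint at all times, and their Hamiltonians vanish for $y$ near $0$ and $3$. Cutting off each Hamiltonian near its moving strand and adding the results gives $\Phi$.
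\end{proof}

To put a set under a graph efficiently, we must prevent its planar slices from enclosing holes. We drain the holes through cables. This is where we use that the complement is connected.

\begin{lemma}\label{domain}
Let $Q_0\subset\C^m$ be a closed cube and $D=(0,\lambda)\times(0,1)$. Let $X\subset\Int Q_0\times D$ be compact with connected complement in $\C^n$, and let $\epsilon>0$. Then there are a continuous $h_0\colon Q_0\to(0,\lambda]$ with $\int h_0<\vol X+\epsilon$, and a compactly supported Hamiltonian diffeomorphism of $\Int Q_0\times D$ which takes $X$ into $\{x<h_0(z)\}$.
\end{lemma}

\begin{proof}
Choose closed rectangles $D_0\subset\Int D_1$ and $D_1\subset D$, with $D_0$ nearly all of $D$ and $X\subset\Int Q_0\times\Int D_0$. Using a fine grid, choose finitely many disjoint closed cubes $Q\subset\Int Q_0$, and for each $Q$ finitely many disjoint closed squares $d\subset\Int D_0$, such that the boxes $Q\times d$ miss $X$ and nearly fill its complement in $Q_0\times D$. Taking slightly smaller squares $d'\subset\Int d$, we may assume that
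\begin{equation}\label{void}
\lambda\vol Q_0-\sum\vol(Q\times d')<\vol X+\epsilon .
\end{equation}

For each box choose an embedded arc $\gamma\colon[0,3]\to D_1$ from $\partial d'$ to $\partial D_1$, meeting $d'$ and $\partial D_1$ only at its ends. We ask that $\gamma([0,1])\subset\Int d$, that $\gamma([2,3])$ miss $D_0$, and that $\gamma$ cross each of $\partial d$ and $\partial D_0$ once, transversally. Arcs belonging to the same $Q$ are to be disjoint and to avoid each other's squares. Let $T_Q$ be the union of $D\setminus\Int D_1$ and all the sets $d'\cup\gamma$ belonging to $Q$. Then $D\setminus T_Q$ is an open disk, of area $a_Q\le\lambda-\sum\area d'$.

We first move the arcs $\{z_Q\}\times\gamma$ off $X$. Let $O$ be $\Int(Q_0\times D_0)$ with the boxes $Q\times d$ removed. Then $O$ is simply connected and $O\setminus X$ is connected. So the part of each arc lying in $O$ is homotopic in $O$, relative to neighborhoods of its ends, to an arc in $O\setminus X$. Since $2n\ge4$, a generic such homotopy is an isotopy of the whole family of arcs.

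This isotopy is induced by a Hamiltonian. Indeed, its velocity prescribes the differential of the Hamiltonian at the points of each moving arc, and we find the values along the arc by integrating from the outer end. Near the inner end the resulting function is constant, and we extend it by that constant over a neighborhood of the box. This is possible because each box has only one arc. We obtain a Hamiltonian diffeomorphism $\Psi$ which is the identity outside $O$ and moves all the arcs off $X$.

Now take thin strips $(-r,r)\times(0,3)$ around the arcs $\gamma$, in area preserving coordinates. For each $Q$ they are to be disjoint from each other, from the squares $d'$ and from $D\setminus\Int D_1$. For small $r$, the part of a strip with $y\le1$ lies in $d$, the part with $y\ge2$ misses $D_0$, and $\Psi$ moves $\{|z-z_Q|<r\}\times(-r,r)\times[1,2]$ off $X$. Let $\Phi$ be given by Lemma \ref{cable} over each strip, using the same $Q'$ for all strips belonging to $Q$. Then $\Psi\Phi(Q'\times T_Q)$ misses $X$. In other words, the part of $X_1=(\Psi\Phi)^{-1}(X)$ lying over $Q'$ projects into a compact subset of the open disk $D\setminus T_Q$.

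There is a compactly supported Hamiltonian isotopy of $D$ which carries this compact subset into $(0,a_Q)\times(0,1)$. Multiply its Hamiltonian by a function of $z$ which equals $1$ near $Q$, choosing these functions with disjoint supports in $\Int Q_0$. The resulting diffeomorphism takes $X_1$ below the graph of the function which equals $a_Q$ on each $Q'$ and $\lambda$ elsewhere. If each $Q'$ fills enough of $Q$, then by \eqref{void} this function has integral less than $\vol X+\epsilon$. Let $h_0\le\lambda$ be a continuous majorant with the same property.
\end{proof}

For the target, cables let us attach nearly all of the remaining volume to the boundary of the surface.

\begin{lemma}\label{target}
Suppose that $M$ is connected, that $\overline U\times\Sigma(\Lambda)\into M$, and that $V_0<\vol M$. Then there are $\Lambda'>0$ and a nonempty finite union of closed cubes $Q'\subset U$ such that
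\[
\bigl(\overline U\times\Sigma(\Lambda)\bigr)\cup\bigl(Q'\times\Sigma(\Lambda+\Lambda')\bigr)\into M
\qquad\text{and}\qquad
\area\Sigma+\Lambda+\Lambda'\vol Q'>V_0 .
\]
\end{lemma}

\begin{proof}
The given embedding is defined near a slightly larger compact product $U^+\times\Sigma^+$. This product has connected boundary, so the complement of its image is connected. Using Darboux charts and a fine grid, we embed in this complement finitely many disjoint boxes $Q\times d_j$. Here $Q\subset U$ is one small closed cube and the $d_j$ are closed squares. Take slightly smaller squares $d_j'\subset\Int d_j$ and put $\Lambda'=\sum\area d_j'$. We can arrange that $\area\Sigma+\Lambda+\Lambda'\vol Q>V_0$.

Form an abstract surface with an area form by joining each $d_j$ to $\Sigma^+$ with a band. In it choose disjoint arcs $\gamma_j$, parametrized by $[0,3]$, running from $\partial\Sigma(\Lambda)$ through the $j$--th band to $\partial d_j'$. We ask that $\gamma_j([0,1])\subset\Int\Sigma^+$ and $\gamma_j([2,3])\subset\Int d_j$.

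Removing the boxes does not disconnect the complement. So our embeddings of $U^+\times\Sigma^+$ and of the boxes extend injectively over the arcs $\{z_Q\}\times\gamma_j$. The stabilizer of a nonzero vector in $\mathrm{Sp}(2n,\R)$ is connected. Hence the derivative along each arc extends to a symplectic bundle isomorphism which agrees with the given one near both ends. By the relative Darboux theorem we obtain a symplectic embedding $\iota$ of a neighborhood of
\[
(U^+\times\Sigma^+)\cup\bigcup_j(\{z_Q\}\times\gamma_j)\cup\bigcup_j(Q\times d_j).
\]

Let $T=\Sigma(\Lambda)\cup\bigcup_j(\gamma_j\cup d_j')$. Apply Lemma \ref{cable} over thin strips around the $\gamma_j$, with $Q'$ filling enough of $Q$ for the required inequality. For small $r$, the resulting map $\Phi$ takes $(\overline U\times\Sigma(\Lambda))\cup(Q'\times T)$ into the domain of $\iota$. So $\iota\circ\Phi$ embeds this set, and it still does so if $T$ is replaced by a small regular neighborhood $T^+$. Now $T^+$ is obtained from $\Sigma(\Lambda)$ by attaching an annulus of area greater than $\Lambda'$. By Moser's theorem $\Sigma(\Lambda+\Lambda')$ embeds in $T^+$ by an area preserving map which is the identity on $\Sigma(\Lambda)$. The lemma follows.
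\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{convex}}\label{sec33}

\begin{proof}[Proof of Theorem \ref{main}]
Only sufficiency needs proof. Put
\[
C_1=2^{n+1}C_0(1+C_g),\qquad C(n)=16\,(4C_0)^{n+1}C_1^2 .
\]
These depend only on $n$. The hypotheses are unchanged if all symplectic forms are multiplied by the same constant, so we may assume that $w(P')=C_1$. Fix $0<\epsilon<1$ with $\vol X+3\epsilon<\vol M$, and let $\Sigma$ have genus $g$ and area $\epsilon$.

We begin with the target. Let $\Lambda=\vol(P')/C_1\ge1$. By Lemma \ref{handles},
\[
\overline U\times\Sigma(\Lambda)\into P(4,2,\dots,2,\Lambda+1+C_g),
\]
and by Theorem \ref{guth} this polydisk embeds in $P'\subset M$. Lemma \ref{target} now gives $Q'$ and $\Lambda'$ with $\Lambda+\Lambda'\vol Q'>\vol X+2\epsilon$.

Next we treat the domain. Define the integer $s_0$ and the number $A$ by
\[
C_0\,w(P)\le4^{-s_0}<4C_0\,w(P),\qquad A=(4C_0)^n\vol P .
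\]
The first hypothesis of the theorem gives $s_0\ge3$. The second gives
\[
16\cdot4^{-s_0}A\le16\,(4C_0)^{n+1}w(P)\vol P\le\frac{w(P')\vol P'}{C_1^2}=\Lambda .
\]
Let $Q_0$ be a dyadic cube of generation $s_0$ and put $\lambda=A/\vol Q_0$. Since $A\ge4^{-ns_0}$, we have $\lambda\ge4^{-s_0}$. So $\Int Q_0\times(0,\lambda)\times(0,1)$ is symplectomorphic to a polydisk of width $4^{-s_0}$ and volume $A$, and $P$ embeds in it by Theorem \ref{guth}. The image of $X$ has connected complement, by Alexander duality. Using Lemma \ref{domain}, we may therefore assume that
\[
X\subset\{z\in\Int Q_0,\ 0<x<h_0(z),\ 0<y<1\},\qquad h_0\le\lambda,\qquad \int h_0<\vol X+\epsilon .
\]

Let $Q$ now range over the dyadic cubes of some generation $S_0>s_0$, and put $a_Q=\max_Qh_0$ for $Q\subset Q_0$. Choose $S_0$ so large that the numbers
\[
V=\sum_{Q\subset Q_0}a_Q\vol Q,\qquad V'=\Lambda'\sum_{Q\subset Q'}\vol Q
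\]
satisfy $V'>0$ and $V<\vol X+\epsilon<\Lambda+V'$. Clearly $V\le A$. Choose $S$ as in Proposition \ref{compare}. Then choose $\delta$ so small that $\chi_{Q_0}=1$ on the projection of $X$. Define nonnegative functions in $\cA$ by
\[
h=\lambda\Bigl(\chi_{Q_0}-\sum_{Q\subset Q_0}\chi_Q\Bigr)+\sum_{Q\subset Q_0}a_Q\chi_Q,
\qquad
H=\Lambda B_0+\Lambda'\sum_{Q\subset Q'}\chi_Q .
\]
At a point of $Q$ where $\chi_{Q_0}=1$, the value of $h$ is a convex combination of $\lambda$ and $a_Q$, so $h\ge h_0$ there. Hence $X\subset R(h)$. By \eqref{average} and Proposition \ref{compare},
\[
h\equiv A(B_{s_0}-B_{S_0})+VB_{S_0}\ \preceq\ \Lambda B_0+V'B_{S_0}\equiv H .
\]
Lemmas \ref{commutators} and \ref{moser} give an embedding of the open set $R(h)$ in $\Sigma[H]$. Finally,
\[
\Sigma[H]\subset\bigl(\overline U\times\Sigma(\Lambda)\bigr)\cup\bigl(Q'\times\Sigma(\Lambda+\Lambda')\bigr)\into M .\qedhere
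\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
By John's theorem, a convex body lies between an ellipsoid and its dilate by the factor $2n$. An affine symplectic map takes this ellipsoid to a standard one, $\{\sum\pi|z_i|^2/a_i\le1\}$. The interior of the body then contains $P(a_1/n,\dots,a_n/n)$, and the body lies in $P(5n^2a_1,\dots,5n^2a_n)$. So there are a constant $c_n$ and, in suitable coordinates, polydisks $P\supset K$ and $P'\subset\Int K'$ with
\[
w(P)\le c_nw(K),\quad\vol P\le c_n\vol K,\quad w(K')\le c_nw(P'),\quad\vol K'\le c_n\vol P' .
\]
We may take $c_n\ge1$. Since $\vol K<\vol K'$, both hypotheses of Theorem \ref{main} hold for $X=K$ and $M=\Int K'$ if $C'(n)=c_n^4\,C(n)$.
\end{proof}

\begin{remark}
The same argument applies with the target $K'$ replaced by any connected $M$ of finite volume, taking for $P'$ a fixed Darboux polydisk. It shows that every convex body $K$ with $\vol K<\vol M$ embeds in $M$, provided that $w(K)$ is below a threshold depending only on $M$.
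\end{remark}

\section{Packing stability for arbitrary shapes}\label{sec4}

To deduce Theorem \ref{pack} we line the copies up inside a thin polydisk. We are allowed to waste a fixed proportion of the volume in doing so, because Theorem \ref{main} recovers it.

\begin{proof}[Proof of Theorem \ref{pack}]
After a dilation and a translation we may assume that $X\subset(0,1)^{2n}$. Fix a Darboux polydisk $P'\subset M$. Let $r_0\le1$, and suppose that $r_1,\dots,r_k\le r_0$ satisfy $\sum r_i^{2n}\vol X<\vol M$.

Round each $r_i$ up to a number $r_i'<2r_i$ of the form $2^{-j}r_0$ with $j\ge0$. Take a row of cubes of side $r_0$ in $\R^{2n}$. Place cubes of sides $r_i'$ in it as dyadic subcubes, in order of decreasing size, starting a new cube of the row only when the previous one is full. Put a translate of $r_iX$ in the interior of the $i$--th small cube.

The union of these translates is compact and has connected complement. It lies in the interior of the used part of the row, which is symplectomorphic to a polydisk $P$ with
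\[
w(P)=r_0^2,\qquad \vol P\le r_0^{2n}+\sum_i(r_i')^{2n}\le1+4^n\,\frac{\vol M}{\vol X}.
\]
The bound on $\vol P$ does not depend on $r_0$, on $k$ or on the $r_i$. So the hypotheses of Theorem \ref{main} hold once $r_0$ is small enough in terms of $X$ and $M$, and we obtain $\bigsqcup_ir_iX\into M$.

Finally, if $k\ge\vol M/\vol(r_0X)$, then every $r$ with $k\vol(rX)<\vol M$ is less than $r_0$. Hence $p_k(X,M)=1$.
\end{proof}

\begin{remark}\label{shell}
Some hypothesis on the complement is needed in every dimension $2n\ge4$. Let $X=\{1\le|z|\le2\}$ and let $M$ be a ball. By Stokes' theorem, the images of the two boundary spheres under a symplectic embedding into $\C^n$ enclose the same volumes as the spheres themselves. So every embedded copy of $rX$ surrounds a cavity in $M$, and this cavity is too small to contain another copy. It follows that $p_k(X,M)\le1-4^{-n}$ for all $k$.
\end{remark}

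\begin{remark}
Theorem \ref{main} is also informative when $\vol X=0$. Suppose that such an $X$ has connected complement; for example, it could be a closed Lagrangian submanifold. A row of $k$ copies of $rX$ lies in a polydisk with $w(P)\vol P=O(kr^{2n+2})$. So for $n\ge n_0$ and small $r$, the number of disjoint symplectically embedded copies of $rX$ in a fixed ball is at least a constant times $r^{-2n-2}$. Placing the copies in disjoint small balls gives only the order $r^{-2n}$.
\end{remark}

\begin{remark}[Lowering the dimension]\label{improve}
We need the dimension to be large only for the estimate on $\sum\theta_u$ in Definition \ref{defn0}. There a small power of $m$ has to dominate $\log m$, so the resulting $n_0$ is enormous, and we have made no attempt to optimize it. The examples of \cite{CH} and \cite{CMM} show that Theorem \ref{pack}, and hence Theorem \ref{main}, is false for $n=2$. We do not know whether they hold for $n=3$. Any packing of the walls which gives the estimate in a lower dimension would prove all three theorems in that dimension, with no change to Sections \ref{sec3} and \ref{sec4}.
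\end{remark}

\end{document}
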